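\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Hp{\mathbb{H}}
\newcommand\E{\mathbb{E}}
\newcommand\av[1]{\langle #1\rangle}

\begin{document}
\title{Lower bounds for the number of sign changes and nodal domains of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nodal set of the Eisenstein series $E(z,\frac12+it)$ of the modular surface as $t\to\infty$. The results are unconditional and hold for every large $t$.

We first show that it changes sign at least $ct$ times along any given smooth curve. This is the order predicted by the random wave model, and it is optimal for real-analytic curves. The best unconditional bound was $t^{1/3-\varepsilon}$, on segments of the axis of symmetry.

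We then show that it has at least $t^{2-\varepsilon}$ nodal domains in any given open set, by finding many points near which it is close to a sum of three plane waves.
\end{abstract}

\section{Introduction}
Let $\phi$ be a real eigenfunction of the Laplacian on a surface, with large frequency $t$. Since $\phi$ oscillates at the scale $1/t$, one expects it to change sign about $t$ times along a fixed curve, and to have about $t^2$ nodal domains in a fixed open set. Upper bounds of these orders go back to Courant for nodal domains, and to Toth and Zelditch (\cite{TZ09}) for analytic curves on which $\phi$ is not too small.

No such lower bounds hold in general, as one sees on the sphere or on the torus. When the geodesic flow is chaotic, they are predicted by Berry's random wave model (\cite{Ber77}) and by the conjecture of Bogomolny and Schmit (\cite{BS02}). They are known for some surfaces of infinite area with a thin trapped set. Jakobson and Naud (\cite{JN17}) found $ct$ zeros of Eisenstein series on generic geodesics of Schottky surfaces of small dimension, and Ingremeau (\cite{Ing16}) found $ct^2$ nodal domains for sums of two distorted plane waves. In both cases, the eigenfunctions are \emph{absolutely convergent} sums of plane waves. On a surface of finite area, this is no longer so.

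\subsubsection*{Eisenstein series on the modular surface}
Let $\Hp=\{z=x+iy;\ y>0\}$ be the hyperbolic plane. For $v=(m,n)\in\R^2\setminus\{0\}$, set
$$Q_v(z)=\frac{|mz+n|^2}{y},\qquad \varphi_v(z)=\log Q_v(z).$$
The Eisenstein series of $SL_2(\Z)$ is the meromorphic continuation of $E(z,s)=\frac12\sum_v Q_v(z)^{-s}$, the sum being over the primitive vectors of $\Z^2$. Let $\vartheta$ be the argument of $\pi^{-s}\Gamma(s)\zeta(2s)$ at $s=\frac12+it$. Then
$$E_t(z):=e^{i\vartheta}E(z,\tfrac12+it)$$
is real, and satisfies $-\Delta E_t=(\frac14+t^2)E_t$.

\subsubsection*{Known lower bounds}
The nodal sets of eigenfunctions on the modular surface were explored numerically by Hejhal and Rackner (\cite{HR92}). Ghosh, Reznikov and Sarnak (\cite{GRS13}) proved that Hecke--Maass forms and Eisenstein series have $t^{1/12-\varepsilon}$ zeros on closed horocycles and, under the Lindel\"of hypothesis, on long segments of the imaginary axis. For $E_t$ on the imaginary axis, Jung and Young (\cite{JY19}) obtained $t^{1/51-\varepsilon}$ sign changes unconditionally, and Zenz (\cite{Zen26}) recently improved this to $t^{1/3-\varepsilon}$. The bound $t^{1-\varepsilon}$ was reached by Ki (\cite{Ki23}) and by Kelmer, Kontorovich and Lutsko (\cite{KKL24}), assuming unproved $L^p$ bounds along the geodesic.

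In these works, nodal domains are obtained from the sign changes and the symmetry $z\mapsto-\bar z$. They all meet the axis of symmetry (they are \emph{inert}, in the language of \cite{GRS13}), and only $O(t)$ domains can meet a compact part of this axis. It is pointed out in \cite{GRS13} that most nodal domains should not be inert, although the existence of a single such domain was not proved there.

\subsubsection*{Main theorems}
Our first theorem settles the question of the order of the number of sign changes, for all curves.

\begin{theorem}\label{thsign}
Let $\gamma$ be a smooth regular arc in $\Hp$. There exist $c>0$ and $t_0$ such that, for every $t\geq t_0$, the function $E_t$ changes sign at least $ct$ times along $\gamma$.
\end{theorem}

If $\gamma$ is compact and real-analytic, for instance a piece of a geodesic or of a horocycle, the number of zeros is therefore exactly of order $t$ (see Remark \ref{upper}). Our second theorem concerns nodal domains.

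\begin{theorem}\label{thdom}
Let $\Omega\subset\Hp$ be a non-empty open set, and let $\varepsilon>0$. There exists $t_0$ such that, for every $t\geq t_0$, the function $E_t$ has at least $t^{2-\varepsilon}$ nodal domains contained in $\Omega$.
\end{theorem}

For bounded $\Omega$ there are $O(t^2)$ such domains (\cite{BM82}), so the exponent is optimal. Taking $\Omega$ away from the axes of symmetry, we obtain domains which are not inert. We are not able to remove the loss $t^{\varepsilon}$ in Theorem \ref{thdom}: we can control the relations between many directions of propagation only near points with rational coordinates. Our methods say nothing about cusp forms.

\subsubsection*{Idea of proof and organisation of the paper}
We start from the idea of \cite{Ing16}. One writes the eigenfunction as a sum of plane waves whose amplitudes are fixed, but whose phases behave randomly when the base point moves. One then finds many points where three of these waves dominate and enclose a stable nodal domain. Related arguments appear in \cite{NS09} and \cite{Bou14}.

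For $E_t$, the plane waves are the $Q_v^{-1/2}e^{\pm it\varphi_v}$ with $|v|\lesssim\sqrt t$, and each dyadic range of $|v|$ carries the same $L^2$ mass. We can understand the phases only when $|v|$ is at most a small power of $t$. These \emph{short} waves carry a small fraction of the mass, so that, unlike in \cite{Ing16}, the remainder is larger than the part we control. In section \ref{waves}, we show that this remainder is spread over all directions, which prevents it from correlating with the short waves.

For Theorem \ref{thsign}, we use a sum of short waves as a test function, in the spirit of \cite{RS05}. The criterion which turns this into sign changes is given in section \ref{criterion}, and it is applied in section \ref{proofsign}. It requires no $L^p$ bound for $E_t$ on the curve, not even for $p=2$.

For Theorem \ref{thdom}, proved in section \ref{proofdom}, we bias the choice of the base point by a weight, as in Soundararajan's resonance method (\cite{Sou08}). A weight spread over many scales can be short and still produce an arbitrarily large bias; a similar gain appears in \cite{BoS17}.

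\section{A criterion for an optimal number of sign changes}\label{criterion}
\subsection{Definitions and statement of the criterion}
The number of sign changes $N(f)$ of a real function $f$ is the supremum of the $n$ for which there are $s_0<\dots<s_n$ with $f(s_{i-1})f(s_i)<0$ for all $i$. We write $h=1/t$. Fix an even function $\phi\in C_c^\infty((-1,1))$ with $\phi\geq0$ and $\int\phi=1$, and define the average over about $R$ wavelengths by
$$\mathcal A_Rf(s)=\int f(s-Rhx)\phi(x)\,dx.$$

\begin{theorem}\label{thcrit}
Let $f=f_t$ be real and $Z=Z_t$ be complex smooth functions, supported in a fixed bounded interval. Set $G=f+h^2f''$. Suppose that, as $t\to\infty$,
\begin{enumerate}
\item[(i)] $\|G\|_{L^2}=O(1)$, and $\lim_{R\to\infty}\limsup_{t\to\infty}\|\mathcal A_RG\|_{L^2}=0$;
\item[(ii)] $\|h^jZ^{(j)}\|_{L^4}=O(1)$ for $j=0,1,2$;
\item[(iii)] $\liminf_{t\to\infty}\big|\int GZ\big|>0$.
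\end{enumerate}
Then $\liminf_{t\to\infty}N(f_t)/t>0$.
\end{theorem}

As in the classical method of Hardy and Littlewood, we will compare $\mathcal A_R|f|$ with $|\mathcal A_Rf|$. The function $f$ may be much larger than $G$, but wherever this happens it is close to a sinusoid, and so it changes sign.

\subsection{Proof of Theorem \ref{thcrit}}
\begin{proof}
Let $A_r$ be the set of $s$ such that $f$ does not take both signs on $[s-rh,s+rh]$. Considering a maximal family of disjoint intervals on which $f$ takes both signs, we see that $|\R\setminus A_r|\leq4rhN(f)$. Suppose that $N(f)=o(t)$ along some sequence. Along this sequence, $|\R\setminus A_r|\to0$ for each fixed $r$.

On an interval $J$ of length $2\pi h$, variation of constants gives $f(s)=a\cos(s/h+b)+e(s)$ with $|e|\leq h^{-1}\int_J|G|$. If $f$ does not take both signs on $J$, then $|a|\leq\sup_J|e|$, so that for $s\in J$,
\begin{equation}\label{sinus}
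|f(s)|\leq G^*(s):=\frac2h\int_{|s'-s|\leq2\pi h}|G(s')|\,ds'.
\end{equation}
Note that $\|G^*\|_{L^2}\leq8\pi\|G\|_{L^2}$.

Fix $R\geq\pi$. The constants $C$ below do not depend on $R$. For $s\in A_R$, the identity $f=G-h^2f''$ and (\ref{sinus}) give
$$\mathcal A_R|f|(s)=|\mathcal A_Rf(s)|\leq|\mathcal A_RG(s)|+R^{-2}\int G^*(s-Rhx)|\phi''(x)|\,dx.$$
We integrate over $A_R$, which contains the $Rh$-neighbourhood of $A_{2R}$, and obtain
$$\|f\|_{L^1(A_{2R})}\leq C\big(\|\mathcal A_RG\|_{L^2}+R^{-2}\big).$$
By (\ref{sinus}), we also have $\|f\|_{L^2(A_{2R})}\leq C$.

The function $\omega=\mathcal A_1\mathbf 1_{A_{2R+1}}$ equals $1$ on $A_{2R+2}$, is supported in $A_{2R}$, and satisfies $|h^j\omega^{(j)}|\leq C$ for $j\leq 2$. We have
$$\Big|\int GZ(1-\omega)\Big|\leq\|G\|_{L^2}\|Z\|_{L^4}|\R\setminus A_{2R+2}|^{1/4}\longrightarrow0.$$
On the other hand, by (ii) and H\"older's inequality,
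$$\Big|\int GZ\omega\Big|=\Big|\int f\,\big(Z\omega+h^2(Z\omega)''\big)\Big|\leq C\|f\|_{L^{4/3}(A_{2R})}\leq C\big(\|\mathcal A_RG\|_{L^2}+R^{-2}\big)^{1/2}.$$
For $R$ large, (i) shows that these two estimates contradict (iii).
\end{proof}

\section{Eisenstein series as sums of plane waves}\label{waves}
We write $A\ll B$ for $A=O(B)$, and $e(x)=e^{2\pi ix}$. A quantity is \emph{negligible} if it is $O(t^{-A})$ for every $A$. The point $z$ always stays in a compact set, so that $Q_v(z)\asymp|v|^2$. Integer vectors are taken modulo sign.

\subsection{Recall of known results}\label{recall}
We will use the following results.

\paragraph{Quantum unique ergodicity (\cite{LS95}, \cite{Jak94}).} The family $E_t/\sqrt{\log t}$ is bounded in $L^2_{loc}(\Hp)$, and its only semiclassical measure, for $h=1/t$, is a multiple of the Liouville measure on $S^*\Hp$.

\paragraph{Shrinking balls (\cite{You16}, see also \cite{Hum18}).} Let $z_0$ be a fixed point of the modular surface, and let $0<a<1/9$. The mean value of $E_t^2$ over a ball of centre $z_0$ and radius $\asymp t^{-a}$ is $(6/\pi+o(1))\log t$.

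\paragraph{Kloosterman fractions (\cite{DFI97}).} If $a\neq0$ is an integer, and $\alpha_m$, $\beta_n$ are complex numbers supported on $M<m\leq2M$ and $N<n\leq2N$, then
\begin{equation}\label{DFI}
\sum_{(m,n)=1}\alpha_m\beta_n\,e\Big(\frac{a\overline m}{n}\Big)\ll_\varepsilon\|\alpha\|_2\|\beta\|_2(|a|+MN)^{3/8}(M+N)^{11/48+\varepsilon},
\end{equation}
where $\overline m$ is the inverse of $m$ modulo $n$.

\paragraph{The zeta function (see \cite{IK04}).} For $t\geq2$ and $1\leq X\leq t$,
\begin{equation}\label{Weyl}
\sum_{m\leq X}m^{2it}\ll X^{1/2}t^{1/6}\log t,\qquad\zeta(\tfrac12+it)\ll t^{1/6}\log^2t,\qquad\zeta(1+2it)^{-1}\ll\log t.
\end{equation}

\paragraph{The phases.} The $\varphi_v$ are Busemann functions: for the hyperbolic metric $g_{\Hp}$, we have $|\nabla\varphi_v|=1$ and $\mathrm{Hess}\,\varphi_v=g_{\Hp}-d\varphi_v\otimes d\varphi_v$. Their derivatives are bounded uniformly in $v$. For each $z$, the map $[v]\mapsto\nabla\varphi_v(z)$ is a diffeomorphism from $\mathbb P^1(\R)$ onto the unit circle. The angle between the lines spanned by two non-parallel integer vectors satisfies $\angle(v,v')\geq(|v||v'|)^{-1}$.

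\subsection{Short and long plane waves}
Fix $0<\tau\leq10^{-3}$, smaller than an absolute constant determined in Proposition \ref{long}, and set
$$T=t^\tau,\qquad\delta=T^{-20},\qquad\rho=T^{-50}.$$

\begin{definition}
A vector of $\Z^2$ is \emph{short} if it is primitive and $|v|\leq T^{10}$. It is \emph{long} if it is not a multiple of a short vector. We denote by $\mathcal S$ the set of short vectors.
\end{definition}

Let $(\chi_j)$ be a smooth partition of unity on $\mathbb P^1(\R)$, subordinate to arcs of length $\asymp\delta$ with bounded overlap, and with $\chi_j^{(n)}\ll_n\delta^{-n}$.

\begin{lemma}\label{decomp}
Set $\theta_v=t\varphi_v-\vartheta$. Uniformly on compact sets, we have $E_t=S+L+o(1)$, where
$$S=2\sum_{v\in\mathcal S}Q_v^{-1/2}\cos\theta_v,\qquad L=2\Re\sum_jL_j,\qquad L_j=\frac{e^{i\vartheta}}{\zeta(1+2it)}\sum_{v\ \mathrm{long}}\chi_j(v)Q_v^{-1/2-it}V(Q_v),$$
and where $x^nV^{(n)}(x)\ll_{n,A}(1+x/t)^{-A}$. In particular, $E_t\ll\sqrt t\log t$.
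\end{lemma}

\begin{proof}
Let $\Gamma_*(s)=\pi^{-s}\Gamma(s)$. The function $\Lambda(s)=\Gamma_*(s)\zeta(2s)E(z,s)$ continues $\Gamma_*(s)\sum_{v\neq0}Q_v^{-s}$. It has poles only at $0$ and $1$, and $\Lambda(s)=\Lambda(1-s)$. Take $s=\frac12+it$, and move the contour in $\int_{\Re u=2}\Lambda(s+u)e^{u^2}\frac{du}u$ to $\Re u=-2$. The poles of $\Lambda$ give a negligible contribution, so that up to a negligible error,
$$E_t=2\Re\Big(\frac{e^{i\vartheta}}{\zeta(2s)}\sum_{v\neq0}Q_v^{-s}V(Q_v)\Big),\qquad V(x)=\frac1{2\pi i}\int_{\Re u=2}\frac{\Gamma_*(s+u)}{\Gamma_*(s)}x^{-u}e^{u^2}\frac{du}u.$$
By Stirling's formula, the quotient is $O(t^{\Re u}e^{\pi|u|})$ for $-\frac14\leq\Re u\leq A$. Moving the contour to one of these two lines gives the bounds on $V$.

If $v$ is short, $\sum_{d\geq1}d^{-2s}V(d^2Q_v)$ is given by the integral defining $V(Q_v)$, with an additional factor $\zeta(2s+2u)$. We move the contour to $\Re u=-\frac14$. The pole at $u=-it$ is negligible, so by (\ref{Weyl}) this sum is $\zeta(2s)+O(Q_v^{1/4}t^{-1/12}\log^2t)$. The total error is $O(T^{15}t^{-1/12}\log^3t)=o(1)$.
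\end{proof}

We will average at the scale $\rho$ in two ways. In each case, $\psi_0\geq0$ is a fixed smooth function of integral $1$, supported in the unit ball of $\C$ or of $\R$:
\begin{align}
\av F&=\int_\C F(z_0+\rho w)\psi_0(w)\,dw,\label{avdisc}\\
\av F&=\int_\R F\big(\gamma(s_0+\rho x)\big)\psi_0(x)\,dx.\label{avcurve}
\end{align}
Here $\gamma$ is a fixed smooth curve parametrised by arclength.

\begin{proposition}\label{long}
If $\tau$ is smaller than an absolute constant, then $\av{|L_j|^2}\ll\delta T$ for the average (\ref{avdisc}), uniformly in $j$ and $z_0$. The same holds for (\ref{avcurve}), uniformly in $j$ and $s_0$, provided the component of $\nabla\varphi_v$ normal to $\gamma$ has modulus at least $\frac14$ for $v\in\mathrm{supp}\,\chi_j$ and $|s-s_0|\leq\rho$.
\end{proposition}

\subsection{Proof of Proposition \ref{long}}
\begin{proof}
Set $Y=1/\rho$. Exchanging the roles of $m$ and $n$ if necessary, we may assume that $|n|\leq2|m|$ on the support of $\chi_j$. Take $m>0$, and write $r=n/m$ and $Q_v(z)=m^2q(r,z)$. With $q=q(r,z)$ and $q'=q(r',z)$, we have
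$$|\zeta(1+2it)|^2\av{|L_j|^2}=\sum_{v,v'\ \mathrm{long}}\frac{(m'/m)^{2it}}{mm'}\mathcal K(r,r',m,m'),$$
where
$$\mathcal K=\chi_j(r)\chi_j(r')\Big\langle(qq')^{-1/2}(q'/q)^{it}\,V(m^2q)\overline{V(m'^2q')}\Big\rangle.$$

\paragraph{Parallel vectors.} For $B\geq T^{10}$, the support of $\chi_j$ contains $O(\delta B^2+1)=O(\delta B^2)$ primitive vectors of length $\asymp B$. Summing over their multiples, and then over dyadic $B$, we find that the terms with $r=r'$ contribute $O(\delta\log^3t)$.

\paragraph{Reduction to small determinants.} Let $r\neq r'$, and set $D=nm'-n'm=mm'(r-r')$. The function $(\log q'-\log q)/(r'-r)$ has bounded derivatives in $z$. Its gradient is bounded from below, and so is its derivative along $\gamma$ in the second case of the statement. Each integration by parts in $\mathcal K$ therefore gains a factor $t\rho|r-r'|$. Together with the decay of $V$, this shows that all pairs are negligible, except those with
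$$|r-r'|\leq Y^2/t\quad\text{and}\quad m,m'\leq Y\sqrt t.$$
For these pairs, $1\leq|D|\leq Y^4$ and $m,m'\geq Y^{-3}\sqrt t$. Both vectors are automatically long, since otherwise $|r-r'|\geq T^{-10}Y^{-1}t^{-1/2}$.

Up to a negligible error, we may thus sum over \emph{all} pairs with $1\leq|D|\leq Y^4$, with a weight $\omega(m/\sqrt t)\omega(m'/\sqrt t)$. Here $\omega$ is a smooth cutoff equal to $1$ on $[Y^{-3},Y]$ and supported in $[Y^{-3}/2,2Y]$. For fixed $D$, the summand is $t^{-1}(m'/m)^{2it}H(r,m/\sqrt t,m'/\sqrt t)$, where
$$H(r,\mu,\mu')=\frac{\omega(\mu)\omega(\mu')}{\mu\mu'}\,\mathcal K\Big(r,r-\frac D{t\mu\mu'},\mu\sqrt t,\mu'\sqrt t\Big).$$
The large parameter disappears from the phase, because
$$t(\log q'-\log q)=-\frac D{\mu\mu'}\int_0^1(\partial_r\log q)\Big(r-\frac{uD}{t\mu\mu'},z\Big)du.$$
Hence $H$ and its derivatives of order at most $5$ are $O(Y^{A})$, for an absolute constant $A$.

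\paragraph{Poisson summation.} Write $m=dm_1$ and $m'=dm_2$ with $(m_1,m_2)=1$. The equation $nm'-n'm=D$ means that $d\mid D$ and $n\equiv(D/d)\overline{m_2}\pmod{m_1}$. Summing over these $n$, we get
$$\sum_nH\Big(\frac n{dm_1},\mu,\mu'\Big)=d\sum_{k\in\Z}\widehat H(dk,\mu,\mu')\,e\Big(\frac{k(D/d)\overline{m_2}}{m_1}\Big),$$
where $\widehat H$ is the Fourier transform in $r$. For $a,b\leq1$, we have $\partial_\mu^a\partial_{\mu'}^b\widehat H(dk,\mu,\mu')\ll Y^A(1+|k|)^{-3}$. By partial summation, it remains to bound
$$\Sigma_k=\sum_{\substack{m_1\leq X_1,\ m_2\leq X_2\\(m_1,m_2)=1}}\Big(\frac{m_2}{m_1}\Big)^{2it}e\Big(\frac{k(D/d)\overline{m_2}}{m_1}\Big),\qquad X_1,X_2\leq2Y\sqrt t.$$
If $k\neq0$, a dyadic decomposition and (\ref{DFI}) give $\Sigma_k\ll|k|^{3/8}Y^3t^{95/96+\varepsilon}$. If $k=0$, M\"obius inversion and (\ref{Weyl}) give $\Sigma_0\ll Yt^{5/6}\log^3t$.

The terms with $r\neq r'$ therefore contribute $O(Y^{A'}t^{-1/100})$ with $A'$ absolute, which is $O(\delta)$ if $\tau$ is small enough. The bound on $\zeta(1+2it)^{-1}$ finishes the proof.
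\end{proof}

\section{Proof of Theorem \ref{thsign}}\label{proofsign}
We parametrise $\gamma$ by arclength $s$, and denote by $\kappa$ its geodesic curvature. We are free to replace $\gamma$ by a short sub-arc and to choose the unit normal. We may therefore assume that
\begin{equation}\label{cases}
\text{either }\kappa\geq\kappa_0>0,\qquad\text{or }\kappa\equiv0.
\end{equation}
Let $(s,n)$ be Fermi coordinates near $\gamma$. Let $\chi\geq0$ be a smooth function, compactly supported in this chart and equal to $1$ near the midpoint of $\gamma$. We set
$$U=\frac{E_t}{\sqrt{\log t}},\qquad f(s)=(\chi U)(s,0),\qquad G=f+h^2f''.$$
Along $\gamma$, the function $E_t$ has at least $N(f)$ sign changes. Theorem \ref{thsign} thus follows from Theorem \ref{thcrit} and from the next two propositions.

\begin{proposition}\label{restr}
The function $G$ satisfies hypothesis (i) of Theorem \ref{thcrit}.
\end{proposition}

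\begin{proposition}\label{test}
There are functions $Z$ satisfying hypotheses (ii) and (iii) of Theorem \ref{thcrit}.
\end{proposition}

\subsection{Proof of Proposition \ref{restr}}
In Fermi coordinates, the Laplacian is $\partial_n^2+\partial_sc\,\partial_s$ up to terms of order one, where $c(s,0)=1$. We extend $c$ from a neighbourhood of $\mathrm{supp}\,\chi$ to $\R^2$, so that $c=1$ on $\{n=0\}$ and outside a compact set. Put
$$P=-h^2\partial_n^2-h^2\partial_sc\,\partial_s-1,\qquad\mathcal N(w)=\|w\|_{H_h^3}+h^{-1}\|Pw\|_{H^1_h},$$
where the $H_h^k$ are the semiclassical Sobolev spaces on $\R^2$. The following lemma is a variant of the estimates on Cauchy data in \cite{CTZ13} and \cite{CHT15}.

\begin{lemma}\label{trace}
For real $w\in C_c^\infty(\R^2)$, we have $\|(1+h^2\partial_s^2)w(\cdot,0)\|_{L^2}\leq C\mathcal N(w)$.
\end{lemma}

\begin{proof}
Write $\mathcal N=\mathcal N(w)$ and $w_1=h\partial_nw$, so that $\|Pw_1\|_{L^2}\leq Ch\mathcal N$. The energy
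$$\mathcal E(n)=\int\big((h\partial_nw_1)^2+w_1^2-c\,(h\partial_sw_1)^2\big)ds$$
satisfies $\mathcal E'=-2\int Pw_1\,\partial_nw_1\,ds-\int\partial_nc\,(h\partial_sw_1)^2ds$. Hence $|\mathcal E(0)|\leq C\mathcal N^2$. Denote by $(\sigma,\nu)$ the semiclassical variables dual to $(s,n)$, and by $B$ the Fourier multiplier with symbol $B(\sigma)=(\sigma^2-1)_+^{1/2}$. We obtain
\begin{equation}\label{energy}
\|h^2\partial_n^2w(\cdot,0)\|^2_{L^2}\leq C\mathcal N^2+\|Bw_1(\cdot,0)\|^2_{L^2}.
\end{equation}

Let $\tilde w=\chi_0(n/\sqrt h)w$, where $\chi_0\in C_c^\infty(\R)$ equals $1$ near $0$. Since $c-1=O(n)$, we have
$$\|(h^2\partial_s^2+h^2\partial_n^2+1)\tilde w\|_{H^1_h}\leq C\sqrt h\,\mathcal N.$$
As $2B(\sigma)|\nu|\leq|\sigma^2+\nu^2-1|$, the same bound holds for $\|Bh\partial_n\tilde w\|_{H_h^1}$. The trace inequality $\|F(\cdot,0)\|_{L^2}\leq h^{-1/2}\|F\|_{H_h^1}$ then shows that the right-hand side of (\ref{energy}) is at most $C\mathcal N^2$. Finally, $(1+h^2\partial_s^2)w=-h^2\partial_n^2w-Pw$ on $\{n=0\}$, and the trace of $Pw$ is $O(\sqrt h\,\mathcal N)$ in $L^2$.
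\end{proof}

\begin{proof}[Proof of Proposition \ref{restr}]
We have $P(\chi U)=hP_1U$, where $P_1$ is a semiclassical differential operator of order one with compactly supported coefficients. By elliptic regularity, $U$ is locally bounded in every $H^k_h$. Thus $\mathcal N(\chi U)=O(1)$, and Lemma \ref{trace} gives $\|G\|_{L^2}=O(1)$.

Next, we apply the lemma to $w=\mathcal A_R(\chi U)$, where $\mathcal A_R$ acts in the variable $s$. The symbol of $\mathcal A_R$ is $a_R(\sigma)=\int\phi(x)e^{-iR\sigma x}dx$, and the principal symbol of $h^{-1}[P,\mathcal A_R]$ is $O(\sigma^2|a_R'(\sigma)|)$. Quantum unique ergodicity gives
$$\limsup_{t\to\infty}\mathcal N(w)^2\leq C\int\big(|a_R(\sigma)|^2+|\sigma^2a_R'(\sigma)|^2\big)d\mu,$$
where $\mu$ is the Liouville measure on a fixed compact part of $S^*\Hp$, and $C$ does not depend on $R$. The integrand is bounded uniformly in $R$, and tends to $0$ as $R\to\infty$ if $\sigma\neq0$. Since $\mu(\{\sigma=0\})=0$, the integral tends to $0$.
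\end{proof}

\subsection{Proof of Proposition \ref{test}}
We will take for $Z$ a sum of short plane waves which cross $\gamma$ transversally. Each of them occurs in $E_t$, which gives a positive contribution to $\int GZ$. We must check that this contribution is not cancelled by the waves arriving in the mirror direction. If $\gamma$ is curved, the curvature prevents this. If $\gamma$ is a geodesic, we have to select our waves.

\paragraph{Step 1: the phases along the curve.}
Let $\sigma_v(s)$ and $\nu_v(s)$ be the tangential and normal components of $\nabla\varphi_v$ at $\gamma(s)$. Then
\begin{equation}\label{deriv}
\sigma_v^2+\nu_v^2=1,\qquad\varphi_v'=\sigma_v,\qquad\varphi_v''=\nu_v^2+\kappa\nu_v.
\end{equation}
Choose an arc $J\subset\mathbb P^1(\R)$ and an interval $I$, on which $\chi(\cdot,0)=1$, such that $\nu_u\geq\frac12$ on $I$ for all $[u]\in J$. For such $u$, at any point of $I$,
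\begin{equation}\label{mono}
\nu_v\geq0\quad\Longrightarrow\quad|\sigma_u-\sigma_v|\gg\angle(u,v).
\end{equation}
We will use the following estimate. If $\Psi'$ is bounded in $C^2(I)$ and $|\Psi'|+|\Psi''|\geq\mu$ on $I$, where $t^{-1}\leq\mu\leq1$, then
\begin{equation}\label{vdc}
\int_Iae^{it\Psi}ds\ll\mu^{-3/2}t^{-1/2}\|a\|_{C^1}.
\end{equation}
Indeed, $I$ splits into $O(1/\mu)$ intervals of length $O(\mu)$, on each of which $|\Psi'|\geq\mu/4$ or $|\Psi''|\geq\mu/4$. One integrates by parts in the first case, and uses van der Corput's lemma in the second.

\paragraph{Step 2: choosing the plane waves.}
Let $\mathcal U_0$ be the set of primitive $u$ with $[u]\in J$ and $|u|\leq T$. In the first case of (\ref{cases}), we take $\mathcal U=\mathcal U_0$.

In the second case, the reflection in the geodesic $\gamma$ transforms $Q_v$ into $Q_{Mv}$, where $M$ is a real matrix conjugate to $\mathrm{diag}(1,-1)$. On $\gamma$, we have $Q_{Mv}=Q_v$, $\sigma_{Mv}=\sigma_v$ and $\nu_{Mv}=-\nu_v$. We call $v\in\mathcal S$ a \emph{partner} of $u\in\mathcal U_0$ if $\angle(u,Mv)\leq t^{-1/10}$. Short vectors make angles at least $T^{-20}$ with each other, so $u$ has at most one partner. If it has one, we set $\lambda_u=|Mv|/|u|$, and otherwise we set $\lambda_u=\infty$. We take
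$$\mathcal U=\mathcal U_0\ \text{ if }M\text{ has integer entries},\qquad\mathcal U=\{u\in\mathcal U_0;\ \lambda_u>4/3\}\ \text{ otherwise}.$$
We claim that in all cases,
\begin{equation}\label{many}
\sum_{u\in\mathcal U}|u|^{-2}\gg\log t.
\end{equation}
This is clear if $\mathcal U=\mathcal U_0$, so suppose that $M$ is not an integer matrix.

Let $u$, $u'$ and $u''=u+u'$ belong to $\mathcal U_0$, with $\det(u,u')=1$. Suppose that none of them is in $\mathcal U$, and let $v,v',v''$ be their partners. With $\eta=T^2t^{-1/10}$, we have
$$|\det(v,v')|=|\det(Mv,Mv')|=\lambda_u\lambda_{u'}(1+O(\eta)).$$
This is a positive integer smaller than $2$, so $\lambda_u\lambda_{u'}=1+O(\eta)$. The same holds for the two other pairs, and so $\lambda_u$ and $\lambda_{u'}$ are $1+O(\eta)$. Thus $(v,v')$ is a basis of $\Z^2$ of size $O(T)$, and $Mv$, $Mv'$ are within $O(\eta T)$ of integer vectors. It follows that $M$ is within $O(\eta T^2)=o(1)$ of an integer matrix, which is false for $t$ large. Hence each such triple meets $\mathcal U$.

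Now let $u$ be primitive, with direction in the middle third of $J$ and with $C\leq|u|\leq T/4$, where $C$ is a large constant. Choose $u'$ with $\det(u,u')=1$ and $|u|^2\leq u\cdot u'<2|u|^2$. Then $u'$ and $u''$ lie in $\mathcal U_0$, and have lengths between $|u|$ and $4|u|$. A given vector belongs to $O(1)$ of these triples, and (\ref{many}) follows.

We fix a non-zero function $\psi\in C_c^\infty(I)$ with $\psi\geq0$, and define along $\gamma$
$$Z=\frac{\psi}{\sqrt{\log t}}\sum_{u\in\mathcal U}Q_u^{-1/2}e^{i\theta_u}.$$

\paragraph{Step 3: hypothesis (ii).}
For $j\leq2$, we have $h^jZ^{(j)}=(\log t)^{-1/2}\sum_ua_ue^{i\theta_u}$ with $\|a_u\|_{C^1}\ll|u|^{-1}$. In the fourth moment, the quadruples with $\{u_1,u_2\}=\{u_3,u_4\}$ contribute $O(1)$. For the others, the phase is $\Psi=\varphi_{u_1}+\varphi_{u_2}-\varphi_{u_3}-\varphi_{u_4}$.

If $u_1\in\{u_3,u_4\}$, then $|\Psi'|\gg T^{-2}$ by (\ref{mono}). Otherwise, we use that $\varphi_u''=H(\sigma_u)$ by (\ref{deriv}), where $H(\sigma)=1-\sigma^2+\kappa\sqrt{1-\sigma^2}$ satisfies $H''\leq-2$. Writing $\sigma_i=\sigma_{u_i}$, at a point where $|\Psi'|\leq1/20$ we have
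$$\Psi''=H(\sigma_1)+H(\sigma_3+\sigma_4-\sigma_1)-H(\sigma_3)-H(\sigma_4)+O(|\Psi'|).$$
The second difference has modulus at least $2|\sigma_3-\sigma_1||\sigma_4-\sigma_1|\gg T^{-4}$.

Hence $|\Psi'|+|\Psi''|\gg T^{-4}$ in all cases. By (\ref{vdc}), these quadruples contribute $O(T^{10}t^{-1/2})$ in total, which proves (ii).

\paragraph{Step 4: hypothesis (iii).}
We have $\int GZ=\int f(Z+h^2Z'')$, and
$$Z+h^2Z''=\frac{\psi}{\sqrt{\log t}}\sum_{u\in\mathcal U}\nu_u^2Q_u^{-1/2}e^{i\theta_u}+O(T/t).$$
By Lemma \ref{decomp} and Step 3,
\begin{equation}\label{corr}
\int GZ=\frac1{\log t}\sum_{u\in\mathcal U}\int\psi\,\nu_u^2Q_u^{-1/2}e^{i\theta_u}(S+L)\,ds+o(1).
\end{equation}

Consider first $L$. We fix $u$, and use a partition of unity to write the integral as a sum of $O(1/\rho)$ terms, each equal to $\rho$ times an average (\ref{avcurve}). In each average, $L_j$ and $\overline{L_j}$ are negligible by integration by parts, unless $|\sigma_u\pm\sigma_v|\leq\delta$ at some point, for some sign and some $v\in\mathrm{supp}\,\chi_j$. Since $\nu_u\geq\frac12$, this leaves $O(1)$ values of $j$, and Proposition \ref{long} applies to them. By the Cauchy--Schwarz inequality, $L$ contributes $O(T\sqrt{\delta T})=o(1)$ to (\ref{corr}).

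The part $S$ gives integrals with phases $\Psi=\varphi_u\pm\varphi_v$, where $v\in\mathcal S$. We use (\ref{deriv}) to bound $|\Psi'|+|\Psi''|$ from below at each point of $I$.
\begin{itemize}
\item For the sign $+$, if $\Psi'=0$, then $|\nu_v|=\nu_u$ and $\Psi''=2\nu_u^2+\kappa(\nu_u+\nu_v)\geq\frac12$. By compactness, $|\Psi'|+|\Psi''|\gg1$.
\item For the sign $-$, with $v\neq u$ and $\nu_v\geq0$, we have $|\Psi'|\gg T^{-11}$ by (\ref{mono}).
\item For the sign $-$, with $\nu_v\leq0$ and $\kappa\geq\kappa_0$, if $\Psi'=0$, then $\Psi''=2\kappa\nu_u\geq\kappa_0$. Again $|\Psi'|+|\Psi''|\gg1$.
\item For the sign $-$, with $\nu_v\leq0$ and $\kappa\equiv0$, we apply (\ref{mono}) to $Mv$. It gives $|\Psi'|\gg t^{-1/10}$, unless $v$ is the partner of $u$.
\end{itemize}
By (\ref{vdc}), up to an error $O(T^{11}t^{-7/20})$, only the terms with the sign $-$ in which $v$ is $u$ or its partner remain.

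The term $v=u$ is $D_u=\int\psi\nu_u^2Q_u^{-1}ds\gg|u|^{-2}$. If $M$ is an integer matrix, the partner is $Mu$, and it also contributes $D_u$. Otherwise, a partner satisfies $Q_v=(1+o(1))\lambda_u^2Q_u$ on $\gamma$, so that its contribution has modulus at most $(\frac34+o(1))D_u$. By (\ref{many}), we get $\Re\int GZ\gg1$. This proves Proposition \ref{test}, and hence Theorem \ref{thsign}. \qed

\begin{remark}\label{upper}
Properties (ii) and (iii) imply that $\sup_\gamma|E_t|\geq1$ for $t$ large. If $\gamma$ is compact and real-analytic, $E_t\circ\gamma$ extends holomorphically to a fixed complex neighbourhood of its interval of definition, where it is $O(e^{Ct})$. As in \cite{TZ09}, Jensen's formula then shows that $E_t$ has $O(t)$ zeros on $\gamma$.
\end{remark}

\section{Proof of Theorem \ref{thdom}}\label{proofdom}
\subsection{From three plane waves to Theorem \ref{thdom}}
We identify $\R^2$ with $\C$, and gradients are now Euclidean. Let $k_1,k_2,k_3$ be the cube roots of unity, and set
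$$g(w)=\cos(k_1\cdot w)+\cos(k_2\cdot w)+\cos(k_3\cdot w).$$
Fix a point $z_0=x_0+iy_0\in\Omega$ with rational coordinates, which is not an elliptic point of $SL_2(\Z)$. We look at $E_t$ at the scale of the wavelength by setting
$$f_z(w)=\frac{E_t(z+y_0w/t)}{\sqrt{\log t}}.$$

\begin{proposition}\label{three}
For $t$ large enough, there exist $K>0$ and a set $\mathcal G\subset B(z_0,\rho)$ of area $\gg T^{-102}$ such that $|f_z(w)-Kg(w)|\leq K/2$ for all $z\in\mathcal G$ and all $|w|\leq4$.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{three} implies Theorem \ref{thdom}]
We have $g(0)=3$. Since $k_1+k_2+k_3=0$, we have $g=-1$ on the boundary of the hexagon $\{\max_j|k_j\cdot w|\leq\pi\}$, which lies in $B(0,4)$. Each $z\in\mathcal G$ thus belongs to a nodal domain of $E_t$ contained in $B(z,4y_0/t)$. These domains cover $\mathcal G$ and have area $O(t^{-2})$, so there are $\gg t^{2-102\tau}$ of them. It suffices to take $\tau<\varepsilon/102$.
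\end{proof}

\subsection{Proof of Proposition \ref{three}}
From now on, $\av\cdot$ is the average (\ref{avdisc}). Let $k$ be a large integer, which will be chosen at the end of this subsection and does not depend on $t$. Implied constants may depend on $k$ and $\tau$, but \emph{the constants $c_0,C_0,C_1,C_2,C_3$ depend only on $z_0$}.

\subsubsection*{The directions at $z_0$}
If $v=(m,n)$ is primitive, $mz_0+n$ is a rational multiple of a Gaussian integer $\alpha_v$ with coprime coordinates. Modulo signs, $v\mapsto\alpha_v$ is a bijection onto the set of such Gaussian integers, and $|\alpha_v|\asymp|v|$. The numbers $\omega_v=\alpha_v/\overline{\alpha_v}$ are pairwise distinct. A direct computation gives, at $z_0$,
\begin{equation}\label{jet}
\xi_v:=y_0\nabla\varphi_v=-i\omega_v,\qquad\partial_{\bar z}^2\varphi_v=\frac{\omega_v^2-2\omega_v}{4y_0^2},\qquad\partial_z\partial_{\bar z}\varphi_v=\frac1{4y_0^2}.
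\end{equation}
For $v\in\mathcal S$, let $a_v=2(Q_v(z_0)\log t)^{-1/2}$, so that $\sum a_v^2\leq C_0$ and $\sum a_v\leq T^{10}$ for $t$ large. By Lemma \ref{decomp} and Taylor's formula, for $|z-z_0|\leq\rho$ and $|w|\leq5$,
\begin{equation}\label{local}
f_z(w)=F_w(z)+\frac{L(z+y_0w/t)}{\sqrt{\log t}}+o(1),\qquad F_w=\sum_{v\in\mathcal S}a_v\cos(\theta_v+\xi_v\cdot w).
\end{equation}

\subsubsection*{The weight}
Let $I_j=\{\xi;\ |\xi-k_j|\leq1/100\}$, and let $P(v)$ be the largest prime factor of $2|\alpha_v|^2$. Put
$$H_k=\sum_{l=1}^k\frac1l,\qquad T_l=T^{1/(lH_k)},\qquad\text{so that}\quad\prod_{l=1}^kT_l=T.$$
For $1\leq l\leq k$, let $\mathcal B_l$ be the set of primitive $v$ such that $\xi_v\in I_1\cup I_2\cup I_3$ and $\alpha_v=\varpi\beta$ in $\Z[i]$, where
$$p=|\varpi|^2\text{ is prime},\qquad T_{l+1}<p\leq T_l,\qquad|\beta|\leq p^{1/5}.$$
For such $v$, we have $P(v)=p$ and $|\alpha_v|\leq T_l^{7/10}$. The $\mathcal B_l$ are therefore disjoint subsets of $\mathcal S$.

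For each prime $p\equiv1\pmod4$, we may fix $\varpi$ with $|\varpi|^2=p$, and let $\beta$ run over the points with coprime coordinates in a sector of fixed aperture, so that $\xi_v\in I_j$. These $\beta$ satisfy $\sum|\beta|^{-2}\gg\log p$ with an absolute constant. Since $\sum_{p\leq x,\,p\equiv1(4)}\frac{\log p}p=\frac12\log x+O(1)$, we obtain for $t$ large
$$M_{l,j}:=\frac12\sum_{v\in\mathcal B_l,\ \xi_v\in I_j}a_v^2\ \geq\ \frac{3c_0\tau}{l^2H_k}.$$
Set $K_l=(\sum_j1/M_{l,j})^{-1/2}$, and $b_v=K_la_v/M_{l,j}$ if $v\in\mathcal B_l$ and $\xi_v\in I_j$. Then $\frac12\sum_{\mathcal B_l}b_v^2=1$ and $b_v\ll a_v$. We define
$$X_l=\sum_{v\in\mathcal B_l}b_v\cos\theta_v,\qquad W=\prod_{l=1}^k\frac{(1+X_l)^2}2,$$
and
$$m_l(w)=\frac12\sum_{v\in\mathcal B_l}a_vb_v\cos(\xi_v\cdot w),\qquad m=\sum_lm_l,\qquad K=\sum_lK_l.$$
The function $m_l/K_l$ is the sum over $j$ of an average of $\cos(\xi\cdot w)$ with $\xi\in I_j$. Hence $|m|\leq3K\ll1$, and
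\begin{equation}\label{shift}
|m(w)-Kg(w)|\leq\frac K4\quad\text{for }|w|\leq4,\qquad\qquad K\geq\sqrt{c_0\tau H_k}.
\end{equation}
So $K$ tends to infinity with $k$, while the length of $W$ does not grow: we have $1+\sum_{\mathcal B_l}b_v\leq T_l$ for $t$ large, and hence $0\leq W\leq T^2$.

The next two lemmas say that, for the weight $W$, the function $f_z$ is typically at bounded distance from $m$.

\begin{lemma}\label{shortW}
Uniformly for $|w|\leq5$, both $\av{F_w^2}$ and $\av{W(F_w-m(w))^2}$ are equal to $\frac12\sum a_v^2+o(1)$.
\end{lemma}

\begin{lemma}\label{longW}
We have $\av W=1+o(1)$. For $t$ large and $|w|\leq5$, we have $\av{W\,L(\cdot+y_0w/t)^2}\leq C_1\log t$.
\end{lemma}

\begin{proof}[Proof that Lemmas \ref{shortW} and \ref{longW} imply Proposition \ref{three}]
Let $\mathcal D(z)=\int_{|w|<5}(f_z-m)^2dw$. By (\ref{local}) and the two lemmas, $\av{W\mathcal D}\leq C_2$ for $t$ large. Let $\mathcal G=\{z\in B(z_0,\rho);\ \mathcal D(z)\leq4C_2\}$. Markov's inequality gives $\av{W\mathbf 1_{\mathcal G}}\geq\frac12$, so $\mathcal G$ has area $\gg\rho^2T^{-2}=T^{-102}$.

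In the variable $w$, we have $\Delta m=-m$ and $\Delta f_z=-(1+O(\rho))f_z$. By interior elliptic estimates, $|f_z-m|\leq C_3$ on $B(0,4)$ for $z\in\mathcal G$ and $t$ large. We now choose $k$ such that $\sqrt{c_0\tau H_k}\geq4C_3$, and conclude by (\ref{shift}).
\end{proof}

\subsection{Proof of Lemmas \ref{shortW} and \ref{longW}}
When we expand a product of our sums into exponentials, we obtain terms indexed by \emph{tuples} $(v_i,\epsilon_i)_i$ with $\epsilon_i=\pm1$. Each term is a constant times $e^{it\Phi}$, where $\Phi=\sum\epsilon_i\varphi_{v_i}$. The modulus of this constant is the \emph{mass} of the tuple. A tuple is \emph{paired} if its entries can be grouped into pairs of the form $(v,1),(v,-1)$.

For an integer $n\geq2$, let $\mathcal O_n$ be the ring obtained from $\Z[i]$ by inverting the primes $\leq n$. If $P(v)=p$, then $\omega_v\in\mathcal O_p$. If moreover $p$ is odd, then $p=\varpi\overline\varpi$, and $\alpha_v$ is divisible by exactly one of the two factors, say $\varpi$. Then $\omega_v$ has a pole at $\overline\varpi$, so that $\omega_v\notin\mathcal O_{p-1}$.

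\begin{lemma}\label{two}
Let $t$ be large, and let $v,v'\in\mathcal B_l$ with $P(v)=P(v')=p$. If $\epsilon\omega_v+\epsilon'\omega_{v'}\in\mathcal O_{p-1}$, then $v=v'$ and $\epsilon=-\epsilon'$.
\end{lemma}

\begin{proof}
Write $\alpha_v=\varpi\beta$. The pole of $\omega_v$ at $\overline\varpi$ must be a pole of $\omega_{v'}$, so that $\alpha_{v'}=\varpi\beta'$. For the poles to cancel, $\overline\varpi$ must divide $\epsilon\beta\overline{\beta'}+\epsilon'\beta'\overline\beta$. This number has modulus at most $2p^{2/5}<|\varpi|$, so it vanishes, and $\epsilon\xi_v=-\epsilon'\xi_{v'}$. The lemma follows, since $I_1\cup I_2\cup I_3$ contains no pair of opposite points.
\end{proof}

\begin{proof}[Proof of Lemma \ref{longW}]
A tuple coming from $W$ has at most two entries in each $\mathcal B_l$. Suppose that $\sum\epsilon_i\omega_{v_i}=0$. The largest of the primes $P(v_i)$ must then occur twice, and by Lemma \ref{two} these two entries cancel. By induction, the tuple is paired. The paired tuples contribute exactly $1$ to $W$.

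For the other tuples, $\sum\epsilon_i\omega_{v_i}$ is a non-zero Gaussian integer divided by $\prod\overline{\alpha_{v_i}}$, and $\prod|\alpha_{v_i}|\leq T^2$. Therefore
\begin{equation}\label{expW}
W=1+\sum_\Phi c_\Phi e^{it\Phi},\qquad\sum_\Phi|c_\Phi|\leq T^2,\qquad T^{-2}\leq|y_0\nabla\Phi(z_0)|\leq2k.
\end{equation}
Each $\av{e^{it\Phi}}$ is negligible, so that $\av W=1+o(1)$.

Write $\tilde L=L(\cdot+y_0w/t)$. The theorem on shrinking balls, (\ref{local}) and Lemma \ref{shortW} give $\av{\tilde L^2}\leq\frac12C_1\log t$.

Next, fix $\Phi$ in (\ref{expW}), and let $\eta=y_0\nabla\Phi(z_0)$. For each $j$, let $\xi^{(j)}$ be the value of $y_0\nabla\varphi_v(z_0)$ at some $v\in\mathrm{supp}\,\chi_j$. We expand $L^2$ into products of $L_j$ or $\overline{L_j}$ with $L_{j'}$ or $\overline{L_{j'}}$. By integration by parts, such a product is negligible in $\av{e^{it\Phi}\tilde L^2}$, unless
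$$|\eta\pm\xi^{(j)}\pm\xi^{(j')}|\ll\delta$$
for the corresponding signs. Given $j$, this leaves $O(1)$ values of $j'$. It also implies that $|\eta\pm\xi^{(j)}|^2=1+O(\delta)$, and hence that
$$\Big|\xi^{(j)}\cdot\frac\eta{|\eta|}\pm\frac{|\eta|}2\Big|\ll\delta T^2.$$
Thus $\xi^{(j)}$ lies in $O(1)$ arcs of length $O(\sqrt\delta\,T)=O(T^{-9})$, and only $O(T^{-9}/\delta)$ products remain. By Proposition \ref{long} and the Cauchy--Schwarz inequality, each of them contributes $O(\delta T)$. We obtain $\av{e^{it\Phi}\tilde L^2}\ll T^{-8}$, and by (\ref{expW}), $\av{W\tilde L^2}=\av{\tilde L^2}+O(T^{-6})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{shortW}]
Let $(\mathsf X_1,\dots,\mathsf X_k,\mathsf F)$ be a centred Gaussian vector such that the $\mathsf X_l$ are independent of variance $1$, $\E\,\mathsf X_l\mathsf F=m_l(w)$ and $\E\,\mathsf F^2=\frac12\sum a_v^2$. (These are the covariances which $X_l$ and $F_w$ would have if the $\theta_v$ were independent and uniform.) We claim that for all exponents $e_l,e\in\{0,1,2\}$,
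\begin{equation}\label{moments}
\Big\langle F_w^e\prod_lX_l^{e_l}\Big\rangle=\E\Big(\mathsf F^e\prod_l\mathsf X_l^{e_l}\Big)+o(1).
\end{equation}
This implies the lemma. Indeed, $\mathsf F-\sum m_l(w)\mathsf X_l$ is independent of the $\mathsf X_l$. For the density $\prod(1+\mathsf X_l)^2/2$, the $\mathsf X_l$ remain independent, with mean $1$ and variance $1$. Hence $\mathsf F$ acquires the mean $m(w)$, and keeps its variance.

\paragraph{Step 1: non-resonant tuples.}
Set $\Xi_v=(1,\omega_v,\omega_v^2)\in\Z\times\Q(i)^2$, and call a tuple \emph{resonant} if $\sum\epsilon_i\Xi_{v_i}=0$. The tuples in (\ref{moments}) have total mass at most $T^{22}$, and satisfy $\prod|\alpha_{v_i}|\ll T^{22}$.

If $\sum\epsilon_i\omega_{v_i}\neq0$, then $|\nabla\Phi|\gg T^{-22}$ on $B(z_0,\rho)$, and $\av{e^{it\Phi}}$ is negligible. If this sum vanishes but the tuple is not resonant, (\ref{jet}) shows that the second derivative of $\Phi$ in some direction has modulus $\gg T^{-44}$ at $z_0$, hence on $B(z_0,\rho)$. By van der Corput's lemma, $\av{e^{it\Phi}}\ll(t\rho^2T^{-44})^{-1/2}$. The non-resonant tuples therefore contribute $O(T^{94}t^{-1/2})=o(1)$.

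\paragraph{Step 2: paired tuples.}
By Wick's formula, the expectation in (\ref{moments}) is the sum of the paired terms, each counted once for each way of pairing it. There is more than one way only if some $v$ occurs four times, and then $v$ belongs to some $\mathcal B_l$. Such tuples have total mass $O(\max b_v^2)=o(1)$.

It remains to show that the resonant tuples which are not paired have total mass $o(1)$. Let $\mathbf e$ be a Haar-distributed character of the discrete group $\Z\times\Q(i)^2$, and set
$$X_l^*=\sum_{v\in\mathcal B_l}b_v\,\Re\,\mathbf e(\Xi_v),\qquad F^*=\sum_{v\in\mathcal S}a_v\,\Re\,\mathbf e(\Xi_v).$$
The total mass of all resonant tuples is exactly $\E\big((F^*)^e\prod(X_l^*)^{e_l}\big)$. Up to $o(1)$, the mass of the paired tuples is the corresponding moment of the Gaussian vector with the same covariance. It is thus enough to prove that $(X_1^*,\dots,X_k^*,F^*)$ is asymptotically Gaussian, and that the product is uniformly integrable. Passing to a subsequence, we may assume that the covariances converge.

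\paragraph{Step 3: a martingale.}
We order the terms by their largest prime factor, as is done for random multiplicative functions in \cite{Har13}. Let $\mathcal F_1$ be the trivial $\sigma$-algebra. For $n\geq2$, let $\mathcal F_n$ be generated by the restriction of $\mathbf e$ to $\Z\times\mathcal O_n^2$. We have $\E(\mathbf e(\Xi)\mid\mathcal F_n)=0$ if $\Xi$ is not in this subgroup.

A fixed real linear combination of the $X_l^*$ and of $F^*$ can be written
$$\sum_pD_p,\qquad D_p=\sum_{P(v)=p}c_v\,\Re\,\mathbf e(\Xi_v),\qquad c_v\ll a_v,$$
and the $D_p$ are martingale differences. Let $s_p=\E D_p^2$. We have $\sum s_p\ll1$ and $s_p\ll1/p$. For fixed $p$, we also have $s_p\ll_p1/\log t$, since $\sum_{P(v)=p}|\alpha_v|^{-2}$ converges. Hence $\max_ps_p\to0$.

A resonant tuple of length four is always paired. Indeed, it has two signs of each kind, and the equations $\omega_1+\omega_2=\omega_3+\omega_4$ and $\omega_1^2+\omega_2^2=\omega_3^2+\omega_4^2$ force $\{\omega_1,\omega_2\}=\{\omega_3,\omega_4\}$. Consequently,
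$$\E D_p^4\leq3s_p^2,\qquad\E D_p^2D_q^2=s_ps_q\ \ (p\neq q),\qquad\E(F^*)^4\ll1.$$
It follows that $\max_p|D_p|\to0$ in $L^4$, and that $\sum D_p^2-\sum s_p\to0$ in $L^2$. By McLeish's theorem (\cite[Theorem 2.3]{McL74}), a sum of martingale differences is asymptotically Gaussian as soon as $\max|D_p|\to0$ in $L^2$ and $\sum D_p^2$ converges in probability to a constant. This gives the convergence in law.

Finally, consider the case of $X_l^*$ alone. Lemma \ref{two} gives $\E(D_p^2\mid\mathcal F_{p-1})=s_p$, and we have $|D_p|\ll p^{-1/2}p^{1/5}$, so that $|D_p|\leq1$ for $t$ large. Since $e^x\leq1+x+x^2$ for $|x|\leq1$, we get $\E\exp(\pm X_l^*)\leq\exp(\sum s_p)=\exp(1)$. All the moments of the $X_l^*$ are thus bounded, and $(F^*)^e\prod(X_l^*)^{e_l}$ is bounded in $L^{3/2}$. This proves (\ref{moments}), and completes the proof of Theorem \ref{thdom}.
\end{proof}

\end{document}
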